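\documentclass[12pt]{amsart}
\usepackage[margin=2.0cm]{geometry}
\usepackage{amsfonts,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\sfe}{{\mathbb S}^{n-1}}
\newcommand{\supp}{{\operatorname{supp}}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\KK}{{\mathcal K}_0^n}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{The $L_p$-Minkowski problem for measures with non-symmetric support}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 52A38, 35J96}
\keywords{$L_p$-Minkowski problem, supercritical exponent, singular measures, minimax}

\begin{document}

\begin{abstract}
If $p<-n$, then every finite Borel measure on $\sfe$ whose support is not symmetric about the origin is the $L_p$-surface area measure of a convex body, and in fact of infinitely many. This fails for each $p\in[-n,0)$. In that range we prove existence for measures that are sufficiently singular at a point whose antipode lies outside the support.
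\end{abstract}

\maketitle

\section{Introduction}

We work in $\R^n$, $n\geq 2$, with scalar product $\langle\cdot,\cdot\rangle$, norm $\|\cdot\|$ and origin $o$. Let $\KK$ be the family of compact convex sets that have interior points and contain $o$, possibly on their boundary. We write $V(K)$ for the volume, $h_K$ for the support function and $S_K$ for the surface area measure of $K\in\KK$ (see Schneider \cite{SCH}). For $p<1$, the \emph{$L_p$-surface area measure} of $K$ is the finite Borel measure on $\sfe$ given by
$$
dS_{K,p}=h_K^{1-p}\,dS_K .
$$
These measures originate in the work of Lutwak \cite{LUT} on the case $p\geq 1$, as does the following question.\\

\textbf{$L_p$-Minkowski problem:} Which finite Borel measures $\mu$ on $\sfe$ are of the form $S_{K,p}$ for some $K\in\KK$?\\

If $d\mu=f\,d\HH^{n-1}$, where $\HH^{n-1}$ is the Hausdorff measure, then the problem is the weak form of the Monge-Amp\`ere equation $h^{1-p}\det(\nabla^2h+hI)=f$ on the sphere.

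For $p\geq 0$ there are existence theorems for general measures. The case $p=1$ is Minkowski's theorem. For $p>1$, see Chou and Wang \cite{CW} and Hug, Lutwak, Yang and Zhang \cite{HLYZ}. For $0<p<1$, Chen, Li and Zhu \cite{CLZ1} solved the problem for all measures that are not concentrated on a great subsphere. Bianchi, B\"or\"oczky, Colesanti and Yang \cite{BBCY} added the measures whose support has a positive hull that is not a linear subspace. For $p=0$, the subspace concentration condition is sufficient, by B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ} and Chen, Li and Zhu \cite{CLZ0}.

For $p<0$, the published existence theorems known to us require $\mu$ to have either a density or a finite support. The main results on densities lie on the two sides of the critical exponent $p=-n$.

\begin{theorem}[Chou and Wang \cite{CW}; Bianchi, B\"or\"oczky, Colesanti and Yang \cite{BBCY}]
\label{known-sub}
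Let $-n<p<0$. A non-zero measure with a density in $L_{\frac n{n+p}}(\sfe)$ is the $L_p$-surface area measure of some $K\in\KK$.
\end{theorem}

\begin{theorem}[Guang, Li and Wang \cite{GLW}]
\label{known-super}
Let $p<-n$. A measure with a density lying between two positive constants is the $L_p$-surface area measure of some $K\in\KK$.
\end{theorem}

Measures with finite support were treated by Zhu \cite{Zhu15,Zhu17} when the support is in general position, and by Shan \cite{Shan}, who gave a homological criterion and settled the case of antipodal support. There are also obstructions. Chou and Wang \cite{CW} found an identity of Kazdan-Warner type for $p=-n$. Du, Liu and Lu \cite{DLL} gave non-existence results for supercritical exponents. Saroglou \cite{SAR} proved that the Lebesgue measure of a great subsphere is not an $L_p$-surface area measure for any $p<1$.

Our main result applies to arbitrary Borel measures in the whole supercritical range. Its only hypothesis concerns the support.

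\begin{theorem}
\label{main}
Let $p<-n$, and let $\mu$ be a finite Borel measure on $\sfe$ with $\supp\,\mu\neq-\supp\,\mu$. Then $\mu=S_{K,p}$ for infinitely many $K\in\KK$.
\end{theorem}

Thus $\mu$ may be singular, may have an unbounded density, and may be concentrated on a hemisphere or on a lower dimensional set. For instance, if $p<-n$, then any measure on a closed hemisphere that charges the open hemisphere is an $L_p$-surface area measure. So is what remains of any measure after an arbitrarily small cap is removed around the antipode of a point of its support. The hypothesis cannot be dropped, by \cite{SAR} or by the Remark at the end of the paper. The range of exponents cannot be enlarged within $p<0$.

\begin{theorem}
\label{sharp}
For every $p\in[-n,0)$, there is a finite Borel measure $\mu$ on $\sfe$ with $\supp\,\mu\neq-\supp\,\mu$ such that $\mu\neq S_{K,p}$ for all $K\in\KK$. If $p=-n$, then one can take the restriction of $\HH^{n-1}$ to the complement of any open cap that is smaller than a hemisphere.
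\end{theorem}

\begin{corollary}
Let $p<0$. The $L_p$-Minkowski problem is solvable for all measures with non-symmetric support if and only if $p<-n$.
\end{corollary}

For $-n\leq p<0$, the method gives existence when $\mu$ is singular enough at one point. Let $\Omega(v,r)$ be the closed spherical cap with center $v$ and radius $r$.

\begin{theorem}
\label{sub}
Let $-n\leq p<0$ and $0<\gamma<|p|/n$. Let $\mu$ be a finite Borel measure on $\sfe$, and let $v\in\sfe$ satisfy $-v\notin\supp\,\mu$. Assume one of the following.
\begin{description}
\item[(i)] $\limsup_{r\to0}r^{-\gamma}\mu(\Omega(v,r))>0$.
\item[(ii)] $\limsup_{r\to0}r^{-(n-1)\gamma}\mu(\Omega(v,r))>0$, and there is a constant $C$ such that $\mu(\omega)\leq C\,\HH^{n-1}(\omega)^\gamma$ for all Borel sets $\omega$ in a neighbourhood of $v$.
\end{description}
Then $\mu=S_{K,p}$ for infinitely many $K\in\KK$.
\end{theorem}

Nothing is assumed about $\mu$ away from $\pm v$. Condition (ii) takes over where Theorem~\ref{known-sub} stops. A density comparable to $\|u-v\|^{-\beta}$ near $v$, with $0<\beta<n-1$, is in $L_{\frac n{n+p}}$ near $v$ if $\beta<(n-1)(n+p)/n$, and it satisfies (ii) if $\beta>(n-1)(n+p)/n$. Condition (i) holds if $v$ is an atom. Consequently, for every $p<0$ the $L_p$-surface area measures are dense among all finite measures in the total variation norm. This bears on the question of necessary conditions for $p<0$ raised in \cite{BBCY}: no non-trivial necessary condition is closed in that norm.

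These results fall short of a characterization of $L_p$-surface area measures, as they give no existence statement when the support is symmetric. Also, our solutions have the origin on their boundary. This is unavoidable when $\mu$ is concentrated on a closed hemisphere.

The proof looks for $K$ inside a very flat cone with apex $o$. The part of $\partial K$ on the boundary of the cone carries no $L_p$-surface area, a fact already exploited in \cite[Section 11]{BBCY} for $0<p<1$. A fixed cone is not enough when $p<0$, because $K$ can collapse against its wall. We therefore let the cone tilt, and treat the tilt as an additional variable. Criticality in this variable nearly centers the projection of $K$ at the origin, and so plays the role of the optimal center in the method of Chou and Wang \cite{CW}. The solution is obtained as a saddle point. Topological arguments of a different kind were used for $p<0$ in \cite{GLW,Shan}. The position and the aperture of the cone are chosen by a standard point-picking argument. The proof of Theorem~\ref{sharp} extends the Chou-Wang identity to an inequality that holds when $o\in\partial K$.

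\section{Preparation}

Throughout the paper $p<0$ and $q=-p$. We write $x=(x',x_n)$ with $x'\in\R^{n-1}$. The closed unit ball of $\R^d$ is $B^d$, its volume is $\kappa_d$, and $B=B^{n-1}$. The $d$-dimensional volume of a convex body $Q\subset\R^d$ is $|Q|$, and its centroid is $\sigma(Q)$. For the following facts, see \cite{SCH} and \cite[Lemma 2.1]{BBCY}.

\begin{lemma}
\label{centroid}
Let $Q$ be a convex body in $\R^d$, and let $\sigma=\sigma(Q)$.
\begin{description}
\item[(i)] $\sigma-\frac1d(x-\sigma)\in Q$ for $x\in Q$, and hence $Q-Q\subset(d+1)(Q-\sigma)$.
\item[(ii)] If $Q\subset\rho B^d$, then $\sigma+\varrho B^d\subset Q$ for $\varrho=|Q|/\big((d+1)\kappa_{d-1}(2\rho)^{d-1}\big)$.
\item[(iii)] If $Q=-Q$, then the polar body $Q^*$ satisfies $|Q|\,|Q^*|\leq\kappa_d^2$.
\end{description}
\end{lemma}

By (i), every $K\in\KK$ satisfies
\begin{equation}
\label{width}
\int_{\sfe}h_{K-K}\,dS_K\leq n(n+1)V(K).
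\end{equation}
If $K_m\to K$ in $\KK$, then $h_{K_m}^{1-p}\to h_K^{1-p}$ uniformly and $S_{K_m}\to S_K$ weakly. Hence $S_{K_m,p}\to S_{K,p}$ weakly.

A finite measure on $\sfe$ is determined by the integrals of the continuous functions $g$ on $\R^n\setminus\{o\}$ that are positively homogeneous of degree $p$. For a finite measure $\mu$ on $\sfe$, a map $T\in{\rm GL}(n)$ and a finite measure $\nu$ on $\R^{n-1}$, we define measures $T\mu$ and $\hat\nu$ on $\sfe$ by requiring, for all such $g$,
$$
\int g\,d(T\mu)=\int g(Tu)\,d\mu(u)\qquad\mbox{and}\qquad\int g\,d\hat\nu=\int g(t,1)\,d\nu(t).
$$

\begin{lemma}
\label{linear}
If $K\in\KK$ and $S_{K,p}=\lambda\,T\mu$ for some $\lambda>0$, then $\mu$ is the $L_p$-surface area measure of a dilate of $T^tK$.
\end{lemma}
\proof If $\phi$ is continuous and $1$-homogeneous, then $\int\phi\,dS_{T^tK}=|\det T|\int\phi(T^{-1}u)\,dS_K(u)$. We take $\phi=g\,h_{T^tK}^{1-p}$. As $h_{T^tK}(T^{-1}u)=h_K(u)$, we obtain $S_{T^tK,p}=\lambda|\det T|\,\mu$. Finally, $S_{aK,p}=a^{n-p}S_{K,p}$ for $a>0$. Q.E.D.\\

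We need the usual minimax principle (see Struwe \cite{STR}) on a convex set, and include its short proof.

\begin{lemma}
\label{minimax}
Let $X\subset\R^N$ be compact and convex, and let $F$ be $C^1$ near $X$. Let $Y$ be a closed Euclidean ball, let $\zeta_0:Y\to X$ be continuous, and set
$$
c=\sup_\zeta\,\min_{Y}F\circ\zeta,
$$
where $\zeta:Y\to X$ runs over the continuous maps that agree with $\zeta_0$ on $\partial Y$. If $F\circ\zeta_0>c$ on $\partial Y$, then there is $x\in X$ with $F(x)=c$ and
\begin{equation}
\label{critical}
\langle\nabla F(x),y-x\rangle\leq0\mbox{ \ for all $y\in X$.}
\end{equation}
\end{lemma}
\proof Let $\pi(x)$ be the point of $X$ nearest to $x+\nabla F(x)$. Then $\pi$ is continuous, $\langle\nabla F(x),\pi(x)-x\rangle\geq\|\pi(x)-x\|^2$, and (\ref{critical}) means $\pi(x)=x$. If the lemma fails, then there are $\varepsilon,a>0$ such that $\|\pi(x)-x\|^2\geq2a$ whenever $|F(x)-c|\leq2\varepsilon$, and $F\circ\zeta_0>c+2\varepsilon$ on $\partial Y$. Let $\chi:X\to[0,1]$ be continuous, equal to $1$ where $|F-c|\leq\varepsilon$, and equal to $0$ where $|F-c|\geq2\varepsilon$. For small $s>0$, the map $\Psi(x)=x+s\chi(x)(\pi(x)-x)$ sends $X$ into $X$ and satisfies $F\circ\Psi\geq F+sa\chi$. If $\min F\circ\zeta>c-\min\{\varepsilon,sa\}$, then $\Psi\circ\zeta$ is admissible and $\min F\circ\Psi\circ\zeta>c$, which is a contradiction. Q.E.D.

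\section{Convex bodies standing on a cone}
\label{seccone}

In this section, $G$ is a convex body of the form
\begin{equation}
\label{Gform}
G=\{x\in\R^n:\,x'\in P\mbox{ and }\|x'\|\leq x_n\leq\phi(x')\},
\end{equation}
where $P\subset\R^{n-1}$ is a convex body containing $o$, and $\phi$ is concave on $P$ with $\phi\geq\|\cdot\|$. Let $H$ be the length of the longest vertical chord of $G$, and set
$$
\sigma=\sigma(P),\qquad N(t)=\max\{H,h_{P-P}(t)\}\mbox{ \ for $t\in\R^{n-1}$.}
$$
The next lemma says that $G$ cannot be flat unless $\sigma$ is far from the origin.

\begin{lemma}
\label{geometry}
We have $|P|H/n\leq V(G)\leq|P|H$. If $\|\sigma\|\leq H$, then the following hold.
\begin{description}
\item[(i)] $P\subset2nHB$, and $0\leq x_n\leq(2n+1)H$ for $x\in G$.
\item[(ii)] $h_{G-G}(t,1)\geq N(t)/(2n+2)$ for all $t$.
\item[(iii)] If also $-\sigma\in P$, then $h_G(t,1)\geq N(t)/(2n)$ for all $t$.
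\end{description}
\end{lemma}
\proof The function $g=\phi-\|\cdot\|$ is concave and non-negative on $P$, with maximum $H$. This gives the volume estimates. For $y\in P$, Lemma~\ref{centroid} (i) provides $\bar y\in P$ with $\sigma=\frac1ny+\frac{n-1}n\bar y$. Therefore
\begin{equation}
\label{concave}
\phi(\sigma)\geq\phi(y)/n\geq\|y\|/n\qquad\mbox{and}\qquad g(\sigma)\geq g(y)/n.
\end{equation}
As $\phi(\sigma)\leq H+\|\sigma\|\leq2H$, we obtain (i).

A longest vertical chord shows that $h_{G-G}(t,1)\geq H$, and (i) gives $h_{G-G}(t,1)\geq h_{P-P}(t)-(2n+1)H$. These two inequalities imply (ii).

If $-\sigma\in P$, then $h_G(t,1)\geq g(o)\geq g(\sigma)/2\geq H/(2n)$ by (\ref{concave}). Moreover $\frac12(P-\sigma)\subset P$, and hence $h_G(t,1)\geq h_P(t)\geq h_{P-P}(t)/(2n)$. Q.E.D.\\

We call a finite Borel measure $\nu$ on $\R^{n-1}$ \emph{$(\gamma,A)$-regular} if
$$
\nu(Q)\leq A|Q|^\gamma\mbox{ \ for every convex body $Q\subset\R^{n-1}$ that contains a translate of $B$.}
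$$
This places no restriction on the structure of $\nu$ at small scales.

\begin{lemma}
\label{bound}
Let $0<\gamma<q/n$ and $A>0$. There are $C_1,v_1>0$, depending only on $n,p,\gamma,A$, with the following property. If $\nu$ is $(\gamma,A)$-regular, $\tau\in\R^{n-1}$, $\|\sigma\|\leq H$ and
\begin{equation}
\label{mass}
\int N(t-\tau)^p\,d\nu(t)\geq\big(8(n+1)^2\big)^{-q},
\end{equation}
then $H^{q-n\gamma}V(G)^\gamma\leq C_1$ and $V(G)\leq v_1$.
\end{lemma}
\proof Let $Q=H(P-P)^*$. Lemma~\ref{geometry} (i) gives $B\subset4nQ$, and Lemma~\ref{centroid} (iii) gives
$$
|Q|\leq\kappa_{n-1}^2H^{n-1}/|P|\leq\kappa_{n-1}^2H^n/V(G).
$$
We have $N\geq H$, and $\{N\leq2^jH\}=2^jQ$ for $j\geq0$. Therefore the integral in (\ref{mass}) is at most
$$
\sum_{j\geq0}(2^jH)^{-q}\,\nu(\tau+2^{j+1}Q)\leq AH^{-q}|Q|^\gamma\sum_{j\geq0}2^{-jq}(8n\,2^j)^{(n-1)\gamma}.
$$
The series converges since $(n-1)\gamma<q$, and the first inequality follows. The second is a consequence of the first, because $V(G)\leq\kappa_{n-1}(2n)^{n-1}H^n$ and $q>n\gamma$. Q.E.D.

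\section{The energy function and its saddle point}
\label{secsaddle}

Theorems~\ref{main} and \ref{sub} will be deduced from the following statement, which is proved in this section and the next.

\begin{prop}
\label{normal}
Let $0<\gamma<q/n$ and $A>0$. There are $\eta,\Theta>0$, depending only on $n,p,\gamma,A$, with the following property. Let $\nu$ be $(\gamma,A)$-regular with $\nu(B)\geq1$. Let $\mu'$ be a measure on $\{u\in\sfe:|u_n|\leq\eta\}$ of total mass at most $\eta$. Then there are $K\in\KK$ and $\lambda>0$ such that
$$
S_{K,p}=\lambda(\hat\nu+\mu'),\qquad o\in\partial K,\qquad K\subset\Theta B^n,\qquad V(K)\geq1/\Theta.
$$
\end{prop}

We will use the cones and the paraboloid
$$
C_\tau=\{x:\,x_n+\langle\tau,x'\rangle\geq\|x'\|\}\quad(\tau\in\R^{n-1}),\qquad D=\{x:\,x_n\leq M-\|x'\|^2/M\}.
$$
The paraboloid contains $\frac M2B^n$, and serves only to provide compactness.

The constants are chosen in the order below. Each depends only on $n,p,\gamma,A$.
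\begin{enumerate}
\item Let $C_1$ and $v_1$ be given by Lemma~\ref{bound} for the pair $(\gamma,2^{(n-1)\gamma}A)$. Let $v_0=4^{-n}\kappa_{n-1}$. We may assume that $v_1\geq v_0$, and we set
$$
c_1=\log v_0,\qquad c_2=\log v_1+\tfrac nq\log2,\qquad\Lambda=c_2-c_1+1,\qquad v_2=2^{-n/q}v_0 .
$$
\item Let $H_0=(C_1v_2^{-\gamma})^{1/(q-n\gamma)}$. By Lemma~\ref{centroid} (ii), there is $r_0>0$ such that every convex body $P\subset2nH_0B$ with $|P|\geq v_2/H_0$ contains $\sigma(P)+2r_0B$. We set
$$
\theta=r_0/4,\qquad\delta=\min\{1/2,\,r_0/(2H_0)\},\qquad R=3+2\Lambda/\delta .
$$
We fix a $C^1$ function $\psi:\R^{n-1}\to[0,\Lambda]$ with $\|\nabla\psi\|\leq\delta$ such that $\psi(\tau)=0$ if $\|\tau\|\leq3$, and $\psi(\tau)=\Lambda$ if $\|\tau\|\geq R$.
\item Choose $R_1>\max\{2,24nRH_0/r_0\}$ so large that $\int_{\|t\|>R_1}\|t\|^p\,d\nu\leq\theta^q/2$ for every $(\gamma,A)$-regular $\nu$. This is possible by a dyadic decomposition, since $(n-1)\gamma<q$. We set
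$$
H_1=\max\left\{4\theta(R_1+R+2),\ \frac{n2^ne^{c_2+\Lambda}}{\kappa_{n-1}(\theta/2)^{n-1}}\right\}.
$$
\item Choose $M>\max\{2,2\theta,12nRH_1\}$ so large that, for $e\in{\mathbb S}^{n-2}$, the set
$$
E_1(e)=\{x:\,\|x'\|\leq M/2,\ \langle x',e\rangle\geq\tfrac56\|x'\|,\ -\tfrac32\|x'\|\leq x_n\leq-\|x'\|\}
$$
has volume at least $v_0e^\Lambda$.
\item Choose $R_2>R$ so large that the set
$$
E_2(e)=\{x:\,\|x'\|\leq\theta/4,\ \langle x',e\rangle\geq\tfrac12\|x'\|,\ (1-\tfrac{R_2}2)\|x'\|\leq x_n\leq-R_1\|x'\|\}
$$
has volume larger than both $e^{c_2+\Lambda}$ and $V(D\cap C_o)$. Let $\rho$ satisfy $D\cap C_\tau\subset\rho B^n$ for all $\tau\in R_2B$.
\item Choose $\eta>0$ so small that $\eta<\min\{\theta^q/2,\,(1+R_1^2)^{-1/2},\,1/R_2,\,\theta/(2\rho)\}$, and that $\varepsilon=n\kappa_n\rho^n\eta$ has the following two properties. First, $\varepsilon\leq\delta v_2$. Second, every convex body $P\subset\rho B$ with $|P|\geq v_2/(2\rho)$ contains $\sigma(P)+(4\rho\varepsilon/v_2)B$.
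\end{enumerate}

Next we discretize. We split $\hat\nu+\mu'$ into the part that comes from $\nu$ restricted to $R_1B$, and the rest. The rest has mass at most $\theta^q$, and lives on unit vectors with $-\eta\leq u_n<(1+R_1^2)^{-1/2}$. We partition $B$, $R_1B\setminus B$ and this band into Borel sets of diameter less than $1/m$, and move the mass of each set to one of its points. This produces measures $\mu_m$ that tend weakly to $\hat\nu+\mu'$. For $p$-homogeneous $g$, they have the form
$$
\int g\,d\mu_m=\sum_{i\in I\cup J}\alpha_i\,g(w_i),\qquad\alpha_i>0,
$$
where $I$ and $J$ are finite, the $w_i$ have distinct directions, and the following hold.
\begin{itemize}
\item If $i\in I$, then $w_i=(t_i,1)$ with $\|t_i\|\leq R_1$. The measure $\nu_m=\sum_{i\in I}\alpha_i\delta_{t_i}$ satisfies $\nu_m(B)\geq1$ and is $(\gamma,2^{(n-1)\gamma}A)$-regular. Indeed, $\nu_m(Q)\leq\nu(Q+B)$, and $Q+B$ lies in a translate of $2Q$ if $Q$ contains a translate of $B$.
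\item If $j\in J$, then $w_j$ is a unit vector whose last coordinate lies in $[-\eta,1/R_1]$. Moreover, $\sum_{j\in J}\alpha_j\leq\theta^q$.
\end{itemize}
We fix $m$ until the last paragraph of Section~\ref{secsolution}. Consider the compact convex sets
$$
Z=\Big\{z\in[0,\infty)^{I\cup J}:\,\sum_{i\in I}\alpha_iz_i=1,\ z_j\leq\theta^p\mbox{ for }j\in J\Big\},\qquad X=Z\times R_2B .
$$
For $(z,\tau)\in X$, we set $h_i=z_i^{1/p}\in(0,\infty]$, so that $h_j\geq\theta$ for $j\in J$, and we define
$$
K=K(z,\tau)=\{x\in D\cap C_\tau:\,\langle x,w_i\rangle\leq h_i\mbox{ for }i\in I\cup J\}.
$$
This is a convex body with $o\in\partial K$, and it depends continuously on $(z,\tau)$. Let $V=V(K)$ and $\Sigma=\sum_{i\in I\cup J}\alpha_iz_i$, so that $1\leq\Sigma\leq2$. The \emph{energy function} is
$$
F(z,\tau)=\log V+\frac nq\log\Sigma-\psi(\tau).
$$

Let $A_i$ be the $\HH^{n-1}$-measure of $\{x\in K:\langle x,w_i\rangle=h_i\}$ divided by $\|w_i\|$. We set $a_i=A_ih_i^{1-p}/V$, with $a_i=0$ if $z_i=0$. Let $P$ and $P_0$ be the orthogonal projections of $K$ and of $K\cap\partial C_\tau$ to $\R^{n-1}$.

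\begin{lemma}
\label{derivative}
The function $F$ is $C^1$ near $X$, and
$$
\frac{\partial F}{\partial z_i}=\frac1q\Big(\frac{n\alpha_i}\Sigma-a_i\Big),\qquad\nabla_\tau V=\int_{P_0}x'\,dx'.
$$
\end{lemma}
\proof The $i$th constraint is redundant when $z_i$ is near $0$, and we omit it for $z_i\leq0$. The hyperplanes $\{\langle x,w_i\rangle=h_i\}$ and the hypersurfaces $\partial D$ and $\partial C_\tau$ meet pairwise in $\HH^{n-1}$-null sets. This is because the $w_i$ have distinct directions, $h_i>0$, $D$ is strictly convex with $o\in{\rm int}\,D$, and $\partial C_\tau$ is a union of rays from $o$. By dominated convergence, $A_i$ and $\int_{P_0}x'\,dx'$ are therefore continuous in $(z,\tau)$. Fubini's theorem gives $\partial V/\partial h_i=A_i$. The length of the vertical chord of $K$ above $x'$ is Lipschitz in $\tau$. For almost all $x'$, its gradient in $\tau$ is $x'$ if $x'\in P_0$, and $o$ otherwise. Integration over $x'$ gives the second formula. Q.E.D.\\

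Some of the $w_j$ may point slightly downwards, so $K$ is not exactly a sheared copy of a body of the form (\ref{Gform}). We therefore introduce
$$
\widetilde K=\{x-se_n:\,x\in K,\ s\geq0\}\cap C_\tau,\qquad G=\{(x',x_n+\langle\tau,x'\rangle):\,x\in\widetilde K\}.
$$
Then $G$ has the form (\ref{Gform}) with the same $P$, and we use $H$, $\sigma$ and $N$ as in Section~\ref{seccone}. Note that $V(G)=V(\widetilde K)$ and $h_{\widetilde K}(t,1)=h_G(t-\tau,1)$, and that the same relation holds for the difference bodies.

\begin{lemma}
\label{compare}
Let $(z,\tau)\in X$.
\begin{description}
\item[(i)] $K\subset\widetilde K\subset2K$, and $\big\|\nabla_\tau V-|P|\,\sigma\big\|\leq\varepsilon$.
\item[(ii)] If $\|\sigma\|\leq H$ and $-\sigma\in P$, then $F(z,\tau)\leq c_2-\psi(\tau)$.
\end{description}
\end{lemma}
\proof A point $y=x-se_n$ of $\widetilde K$ lies in $D\cap C_\tau$, so $s\leq2\rho$. It satisfies every constraint whose normal has non-negative last coordinate. For the other constraints, $\langle y,w_j\rangle\leq h_j+2\eta\rho\leq2h_j$. Hence $y/2\in K$. Up to a null set, $P\setminus P_0$ is covered by the projections of the facets of $K$ whose unit normals have last coordinate in $[-\eta,0)$. Its measure is thus at most $\eta\,n\kappa_n\rho^{n-1}$, and (i) follows.

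In the situation of (ii), Lemma~\ref{geometry} (iii) gives $h_i\geq h_K(w_i)\geq N(t_i-\tau)/(4n)$ for $i\in I$. Since $\sum_{i\in I}\alpha_ih_i^p=1$, condition (\ref{mass}) holds for $\nu_m$. Lemma~\ref{bound} yields $V\leq v_1$. Q.E.D.

\begin{lemma}
\label{saddle}
There is $(z,\tau)\in X$ that satisfies (\ref{critical}), $c_1\leq F(z,\tau)\leq c_2$ and $\|\tau\|<R_2$.
\end{lemma}
\proof Let $z\in Z$ and $\tau=R_2e$ with $\|e\|=1$. We claim that $E_2(e)\subset K(z,\tau)$. A point $x\in E_2(e)$ lies in $D\cap C_\tau$. It satisfies $\langle x,w_i\rangle\leq0$ for $i\in I$, and $\langle x,w_j\rangle\leq\|x'\|+\eta|x_n|\leq\theta$ for $j\in J$. This proves the claim, and therefore
\begin{equation}
\label{boundary}
F(z,\tau)>c_2\quad\mbox{and}\quad V(K(z,\tau))>V(K(z,o))\qquad\mbox{if $\|\tau\|=R_2$.}
\end{equation}

Define $z^0\in Z$ by $z_i^0=1/\nu_m(B)$ if $i\in I$ and $t_i\in B$, and by $z^0_i=0$ otherwise. Then
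$$
K(z^0,\tau)\supset\{x\in D\cap C_\tau:\,x_n+\|x'\|\leq1\}.
$$
This set contains $\{x:\|x'\|\leq\frac14,\ \langle x',\tau\rangle\geq0,\ \frac14\leq x_n\leq\frac34\}$, whose volume is at least $v_0$. If $\|\tau\|\geq3$, then it also contains $E_1(\tau/\|\tau\|)$. Hence $F(z^0,\tau)\geq c_1$ for all $\tau\in R_2B$.

Let $c$ be the minimax value of Lemma~\ref{minimax} for $Y=R_2B$ and $\zeta_0(\tau)=(z^0,\tau)$. We have just shown that $c\geq c_1$. For $z=z^0$, all the constraints bound $x_n$ from above. So $P_0=P$, and $V$ is a convex function of $\tau$, being the integral of positive parts of affine functions of $\tau$. By (\ref{boundary}), we have
$$
|P|\,\langle\sigma,\tau\rangle=\langle\nabla_\tau V,\tau\rangle>0\qquad\mbox{if $z=z^0$ and $\|\tau\|=R_2$.}
$$
By Brouwer's theorem, the image of every admissible map $\zeta$ contains a point at which $\sigma=o$. Lemma~\ref{compare} (ii) now gives $c\leq c_2$. In view of (\ref{boundary}), Lemma~\ref{minimax} applies, and the point that it provides has $\|\tau\|<R_2$. Q.E.D.

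\section{The saddle point is a solution}
\label{secsolution}

From now on, $(z,\tau)$ is the point given by Lemma~\ref{saddle}. The bounds on $F$, $\Sigma$ and $\psi$ give
\begin{equation}
\label{volume}
v_2\leq V\leq e^{c_2+\Lambda}.
\end{equation}
We show that none of the artificial restrictions is active at this point.

\begin{lemma}
\label{tilt}
We have $\|\sigma\|\leq2\delta H\leq H$, $\|\tau\|<R$, and $K\subset6nRH\,B^n$. Moreover, $K$ does not meet $\partial D$.
\end{lemma}
\proof Since $\|\tau\|<R_2$, condition (\ref{critical}) gives $\nabla_\tau V=V\nabla\psi(\tau)$. By Lemma~\ref{compare} (i),
\begin{equation}
\label{sigma}
|P|\,\|\sigma\|\leq V\|\nabla\psi(\tau)\|+\varepsilon\leq2\delta V\leq2\delta|P|H .
\end{equation}
This is the first claim.

Suppose that $\|\tau\|\geq R$, so that $\nabla\psi(\tau)=o$. We have $P\subset\rho B$ and $|P|\geq v_2/(2\rho)$, and hence (\ref{sigma}) gives $\|\sigma\|\leq2\rho\varepsilon/v_2$. The choice of $\eta$ implies that $-\sigma\in P$. Lemma~\ref{compare} (ii) then yields $F\leq c_2-\Lambda<c_1$, which is a contradiction. Therefore $\|\tau\|<R$, and Lemma~\ref{geometry} (i) gives $K\subset6nRH\,B^n$.

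Because $M>12nRH_1$, it remains to prove that $H\leq H_1$. We may assume that $H\geq4\theta(R_1+R+2)$. Let $y$ be the midpoint of a longest vertical chord of $\widetilde K$. The upper end of the chord belongs to $K$, and $y/2\in K$. So the point $x=y/4$ lies in $\frac12D$ and satisfies
$$
\langle x,w_i\rangle\leq h_i-\tfrac H8\ \ (i\in I),\qquad\langle x,w_j\rangle\leq h_j-\tfrac\theta2\ \ (j\in J),\qquad x_n+\langle\tau,x'\rangle-\|x'\|=\tfrac H8 .
$$
It follows that $x+\frac\theta2B^n\subset K$, and hence $|P|\geq\kappa_{n-1}(\theta/2)^{n-1}$. On the other hand, $|P|H/n\leq V(G)\leq2^ne^{c_2+\Lambda}$. Thus $H\leq H_1$. Q.E.D.

\begin{lemma}
\label{multiplier}
There is $\lambda_0\geq n/\Sigma$ such that $a_i=\lambda_0\alpha_i$ for all $i\in I$. For $j\in J$, we have $a_j\leq n\alpha_j/\Sigma$, with equality if $h_j>\theta$.
\end{lemma}
\proof We combine (\ref{critical}) with Lemma~\ref{derivative}. For $j\in J$, we have $a_j\geq n\alpha_j/\Sigma$ if $z_j<\theta^p$, and $a_j\leq n\alpha_j/\Sigma$ if $z_j>0$. The first statement excludes $z_j=0$, and the claim for $J$ follows.

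On the simplex $\sum_{i\in I}\alpha_iz_i=1$, condition (\ref{critical}) gives $\lambda_0\in\R$ such that $a_i\geq\lambda_0\alpha_i$ for all $i\in I$, with equality if $z_i>0$. By Lemma~\ref{tilt}, $\partial K$ consists of facets with normals $w_i$ and of a subset of $\partial C_\tau$. The latter does not contribute to $\int h_K\,dS_K=nV$. Hence $\sum_{i\in I\cup J}a_iz_i=n$, that is,
\begin{equation}
\label{sumrule}
\lambda_0=n-\sum_{j\in J}a_jz_j\geq n-\frac{n(\Sigma-1)}\Sigma=\frac n\Sigma .
\end{equation}
In particular $a_i>0$, and so $z_i>0$, for all $i\in I$. Q.E.D.

\begin{lemma}
\label{inactive}
We have $H\leq H_0$, and $h_j>\theta$ for all $j\in J$.
\end{lemma}
\proof Let $b_i=h_{K-K}(w_i)$. Lemma~\ref{multiplier} gives $A_i\geq\frac n2V\alpha_ih_i^{p-1}$ for $i\in I$, and (\ref{width}) gives $\sum_{i\in I}A_ib_i\leq n(n+1)V$. Thus $\sum_{i\in I}\alpha_ih_i^{p-1}b_i\leq2n+2$. By H\"older's inequality,
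$$
1=\sum_{i\in I}\alpha_ih_i^p\leq\Big(\sum_{i\in I}\alpha_ih_i^{p-1}b_i\Big)^{\frac q{q+1}}\Big(\sum_{i\in I}\alpha_ib_i^p\Big)^{\frac1{q+1}},
$$
and therefore $\sum_{i\in I}\alpha_ib_i^p\geq(2n+2)^{-q}$. Lemmas~\ref{geometry} (ii) and \ref{compare} (i) give $b_i\geq N(t_i-\tau)/(4n+4)$. So (\ref{mass}) holds for $\nu_m$. As $V(G)\geq v_2$, Lemma~\ref{bound} yields $H\leq H_0$.

Now $P\subset2nH_0B$ and $|P|\geq v_2/H_0$, so $\sigma+2r_0B\subset P$. Since $\|\sigma\|\leq2\delta H_0\leq r_0$, we obtain $r_0B\subset P$. If $j\in J$, then $\|w_j'\|\geq\frac12$, and the last coordinate of $w_j$ has absolute value at most $1/R_1$. Hence
$$
h_j\geq h_K(w_j)\geq\frac{r_0}2-\frac{6nRH_0}{R_1}>\frac{r_0}4=\theta .
$$
Q.E.D.\\

\noindent\emph{Proof of Proposition~\ref{normal}.} By Lemmas~\ref{multiplier} and \ref{inactive}, equality holds in (\ref{sumrule}), and so $a_i=n\alpha_i/\Sigma$ for all $i\in I\cup J$. The part of $\partial K$ on $\partial C_\tau$ does not contribute to $S_{K,p}$. Therefore every continuous $p$-homogeneous $g$ satisfies
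$$
\int g\,dS_{K,p}=\sum_{i\in I\cup J}g(w_i)\,h_i^{1-p}A_i=\frac{nV}\Sigma\int g\,d\mu_m .
$$
We have found $K_m\in\KK$ and $\lambda_m>0$ with $S_{K_m,p}=\lambda_m\mu_m$. They satisfy $o\in\partial K_m$, $K_m\subset6nRH_0B^n$ and $V(K_m)\geq v_2$, and $nv_2/2\leq\lambda_m\leq ne^{c_2+\Lambda}$ by (\ref{volume}). Blaschke's selection theorem and the weak continuity of $S_{K,p}$ allow us to pass to the limit along a subsequence. Q.E.D.

\section{Proof of Theorems~\ref{main} and \ref{sub}}

In both theorems there is $v\in\supp\,\mu$ with $-v\notin\supp\,\mu$, and we may assume that $v=e_n$. By Lemma~\ref{linear}, we may replace $\mu$ by $T\mu$, where $Tu=(au',u_n)$ and $a$ is large. After this replacement, $\supp\,\mu$ contains no positive multiple of $-(t,1)$ with $t\in B$. Let $\mu_0$ be the finite measure on $B$ such that $\hat\mu_0$ is the restriction of $\mu$ to the directions of the vectors $(t,1)$, $t\in B$. Then $o\in\supp\,\mu_0$.

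The central projection between a small cap around $v$ and $B$ is bi-Lipschitz, and it carries the original measure to a measure comparable to $\mu_0$. So the assumptions of Theorem~\ref{sub} become
\begin{description}
\item[(i)] $\limsup_{r\to0}r^{-\gamma}\mu_0(rB)>0$;
\item[(ii)] $\limsup_{r\to0}r^{-(n-1)\gamma}\mu_0(rB)>0$, and $\mu_0(Q)\leq C|Q|^\gamma$ for all convex bodies $Q\subset\R^{n-1}$.
\end{description}

\begin{lemma}
\label{zoom}
Let $0<\gamma<q/n$ and $A>0$. Assume that there are balls $W_k=t_k+d_kB\subset B$ and radii $r_k>0$ such that the numbers $m_k=\mu_0(t_k+r_kB)$ are positive,
\begin{equation}
\label{zoom1}
\lim_{k\to\infty}\frac{(r_k/d_k)^q}{m_k}=0,
\end{equation}
and every convex body $Q\subset\R^{n-1}$ that contains a ball of radius $r_k$ satisfies
\begin{equation}
\label{zoom2}
\mu_0(Q\cap W_k)\leq A\,m_k\big(|Q|/r_k^{n-1}\big)^\gamma .
\end{equation}
Then $\mu=S_{K,p}$ for infinitely many $K\in\KK$.
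\end{lemma}
\proof As $m_k$ is bounded, (\ref{zoom1}) implies that $r_k/d_k\to0$ and $r_k\to0$. Let
$$
T_ku=\big((u'-u_nt_k)/r_k,\,u_n\big),
$$
and let $\nu_k$ be the image of $m_k^{-1}\mu_0|_{W_k}$ under $t\mapsto(t-t_k)/r_k$. For large $k$, the measure $\nu_k$ is $(\gamma,A)$-regular and $\nu_k(B)=1$. We can write $m_k^{-1}T_k\mu=\hat\nu_k+\mu_k'$, where $\mu'_k$ comes from the part of $\mu$ outside the directions $(t,1)$, $t\in W_k$.

Since $\mu$ does not charge the opposite directions, this part lives on unit vectors $u$ with $\|u'-u_nt_k\|\geq d_k|u_n|$. For such $u$, we have
$$
1\leq\|u'-u_nt_k\|+2|u_n|\leq\frac3{d_k}\,\|u'-u_nt_k\|.
$$
Thus $\|T_ku\|\geq d_k/(3r_k)$, and $|u_n|\leq(r_k/d_k)\|T_ku\|$. It follows that $\mu_k'$ lives on $\{|u_n|\leq r_k/d_k\}$, and that its mass is at most $(3r_k/d_k)^q\mu(\sfe)/m_k$.

By (\ref{zoom1}), Proposition~\ref{normal} applies for all large $k$, and gives a body $K_k$. By Lemma~\ref{linear}, $\mu$ is the $L_p$-surface area measure of a dilate of $T_k^tK_k$. The ratio of the circumradius to the inradius of $K_k$ is bounded, while $\|T_k\|\,\|T_k^{-1}\|\to\infty$. So that ratio tends to infinity for $T_k^tK_k$, and infinitely many of these solutions are distinct. Q.E.D.\\

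In the proofs below, $c$ denotes positive constants that do not depend on the scale.\\

\noindent\emph{Proof of Theorem~\ref{main}.} As $q>n$, we may take $\gamma=1$. Fix $\ell$ so large that $q(1-\frac{n-1}\ell)>n-1$. For small $r>0$, let $t_r$ maximize the upper semicontinuous function
$$
t\mapsto(1-\|t\|)^\ell\mu_0(t+rB)
$$
on $B$. Set $d=(1-\|t_r\|)/2$, $W=t_r+dB$ and $m=\mu_0(t_r+rB)$. We have $\mu_0(\frac12B)>0$, and $\frac12B$ is covered by $O(r^{1-n})$ balls of radius $r$ with centers in $\frac12B$. Hence $(2d)^\ell m\geq cr^{n-1}$. This gives $m\geq cr^{n-1}$ and $d\geq cr^{(n-1)/\ell}$, so (\ref{zoom1}) holds as $r\to0$.

If $t\in W$, then $1-\|t\|\geq d$, and maximality gives $\mu_0(t+rB)\leq2^\ell m$. Let $Q$ contain a ball of radius $r$, and take a maximal $r$-separated subset of $Q\cap W$. The balls of radius $r$ around its points cover $Q\cap W$. The balls of radius $r/2$ have disjoint interiors and lie in a translate of $\frac32Q$. So there are at most $3^{n-1}|Q|/(\kappa_{n-1}r^{n-1})$ points. This proves (\ref{zoom2}), and Lemma~\ref{zoom} applies. Q.E.D.\\

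\noindent\emph{Proof of Theorem~\ref{sub}.} In case (ii), we take $W_k=B$, and $r_k\to0$ with $\mu_0(r_kB)\geq cr_k^{(n-1)\gamma}$. Then (\ref{zoom2}) is clear, and (\ref{zoom1}) follows from $q>(n-1)\gamma$.

In case (i), we increase $\gamma$ slightly, so that the upper limit becomes infinite. Fix $\ell$ with $q(1-\gamma/\ell)>\gamma$. For $s>0$, let $(t_s,r_s)$ maximize
$$
(1-\|t\|)^\ell\,r^{-\gamma}\mu_0(t+rB)\qquad\mbox{over $t\in B$ and $r\geq s$.}
$$
Set $d=(1-\|t_s\|)/2$, $W=t_s+dB$ and $m=\mu_0(t_s+r_sB)$. The maximum tends to infinity as $s\to0$. Hence $r_s\to0$, and for small $s$ we have $m\geq r_s^\gamma$ and $d\geq cr_s^{\gamma/\ell}$. This gives (\ref{zoom1}).

By maximality, $\mu_0(t+rB)\leq2^\ell m(r/r_s)^\gamma$ for $t\in W$ and $r\geq r_s$. Let $Q$ have diameter $r$ and contain a ball of radius $r_s$. Then $|Q|\geq c\,r\,r_s^{n-2}$, and $Q\cap W\subset t+rB$ for any $t\in Q\cap W$. This proves (\ref{zoom2}), and Lemma~\ref{zoom} applies. Q.E.D.

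\section{Proof of Theorem~\ref{sharp}}

Let $0<q\leq n$, let $k=\min\{n,\lfloor q\rfloor+2\}$, and let $L$ be the linear hull of $e_1,\ldots,e_k$. We choose $\beta\in[0,1)$ and $\delta>0$ such that
\begin{equation}
\label{beta}
\beta\leq k-q\qquad\mbox{and}\qquad\beta-\delta(k-q-\beta)\geq1-\frac qn .
\end{equation}
If $q=n$, then we take $\beta=0$ and any $\delta$. If $q<n$, then we take $\beta$ strictly between $1-\frac qn$ and $\min\{1,k-q\}$, and $\delta$ small. Define
$$
U=\{u\in L:\,u_k<0,\ \|u-u_ke_k\|<\delta|u_k|\},\qquad f(u)=|u_k|^{-\beta}\|u\|^{\beta-k+q}.
$$
Let $\mu$ be the finite measure $f\,d\HH^{k-1}$ on $\Xi=(\sfe\cap L)\setminus U$. Its support contains $e_k$ but not $-e_k$. For $q=n$, it is the measure named in the theorem.

Suppose that $\mu=S_{K,p}$ with $K\in\KK$, and write $h=h_K$. Then $\mu(\{h=0\})=0$, and $dS_K=h^{p-1}d\mu$ on $\{h>0\}$. If $h(w)=0$ for some $w\in\Xi$, then $h(u)\leq C\|u-w\|$. As $f\geq1$ on $\Xi$ and $q+1\geq k-1$, this would make $S_K$ infinite. Hence $h>0$ on $\Xi$. Let $\Xi_0=\{u\in\sfe:h(u)=0\}$.

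\begin{lemma}
\label{flow}
There are $a\in L$ and $b\in\R^n$ such that $a_k=1$, $\|a-e_k\|<\delta$, the orthogonal projection of $b$ to $L$ is $e_k$, and
\begin{equation}
\label{sign}
\langle x,a\rangle\langle b,u\rangle\leq0\mbox{ \ for all $x\in K$ and $S_K$-almost all $u\in\Xi_0$.}
\end{equation}
\end{lemma}
\proof If $S_K(\Xi_0)=0$, then we take $a=b=e_k$. Otherwise, let $Y$ be the convex hull of $\Xi_0$. It is compact, $h=0$ on $Y$, and $o\notin Y$ since $K$ has interior points. Thus $Y\cap L\subset U$.

If $Y\cap L=\emptyset$, then some vector of $L^\perp$ has negative scalar product with all points of $Y$. This contradicts $\int u\,dS_K(u)=o$, because $S_K$ is concentrated on $\Xi_0\cup L$. So there is $w\in Y\cap U$, and we set $a=w/w_k$. As $h(w)=0$ and $w_k<0$, we have $\langle x,a\rangle\geq0$ on $K$.

The set $Y$ is disjoint from the subspace $L\cap e_k^\perp$. Hence there is $b$ orthogonal to this subspace such that $\langle b,\cdot\rangle<0$ on $Y$. From $\langle b,w\rangle=b_kw_k<0$ we get $b_k>0$, and we normalize $b$ so that $b_k=1$. Q.E.D.\\

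For $t\geq0$, we consider the map $T_tu=u+tu_ka$ of $L$, whose determinant is $1+t$, and the function
$$
\Phi(t)=\int_\Xi h(T_tu)^p\,d\mu(u).
$$
It is finite for small $t$, and $\Phi(0)=\int h\,dS_K=nV(K)$. We estimate its right derivative at $0$ in two ways.

The restriction of $h$ to $L$ is differentiable at $\mu$-almost every $u$. At such $u$, we have $\partial_ah(u)=\langle x,a\rangle$ for every $x\in\partial K$ with exterior normal $u$. Let $\mathbf n(x)$ denote the exterior unit normal at $x$. By dominated convergence,
$$
\Phi'(0)=-q\int_\Xi u_k\,\partial_ah\;h^{p-1}\,d\mu=-q\int_{\{x\in\partial K:\,h(\mathbf n(x))>0\}}\langle x,a\rangle\langle b,\mathbf n(x)\rangle\,d\HH^{n-1}(x).
$$
By the divergence theorem, the integral of the last integrand over all of $\partial K$ is $\langle a,b\rangle V(K)=V(K)$. By (\ref{sign}), the omitted part of that integral is non-positive. Therefore
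\begin{equation}
\label{upper}
\Phi'(0)\leq-qV(K)=-\frac qn\,\Phi(0).
\end{equation}

On the other hand, $h^pf$ is homogeneous of degree $-k$ on $L$, so a linear change of variables gives
$$
(1+t)\Phi(t)=\int_{(\sfe\cap L)\setminus T_tU}h(u)^pf(T_t^{-1}u)\,d\HH^{k-1}(u).
$$
On the slice $\{u_k=-1\}$, the cone $T_tU$ is the image of $U$ under the homothety with center $-a\in U$ and ratio $1/(1+t)$. Hence $T_tU\subset U$, and $\sfe\cap(U\setminus T_tU)$ has $\HH^{k-1}$-measure at least a constant times $t$. On this set the integrand is bounded below by a positive constant.

For $u\in\Xi$, we have $T_t^{-1}u=u-\frac t{1+t}u_ka$. Its $k$th coordinate is $u_k/(1+t)$. Its norm is at most $1+\delta t+O(t^2)$, because $-u_k\langle u,a\rangle\leq\delta$. So there is $c>0$ such that, for small $t>0$,
$$
(1+t)\Phi(t)\geq(1+t)^\beta\big(1+\delta t+O(t^2)\big)^{-(k-q-\beta)}\Phi(0)+ct .
$$
Together with (\ref{beta}), this gives
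$$
\Phi'(0)\geq\big(\beta-1-\delta(k-q-\beta)\big)\Phi(0)+c>-\frac qn\,\Phi(0),
$$
which contradicts (\ref{upper}). Q.E.D.\\

\noindent{\bf Remark } The same computation shows that the hypothesis of Theorem~\ref{main} cannot be replaced by the requirement that $\supp\,\mu$ spans $\R^n$; compare the examples in \cite{DLL}. Let $q>n$ and $d\mu=\|u'\|^{q-n}\,d\HH^{n-1}$, and suppose that $\mu=S_{K,p}$. As above, the finiteness of $S_K$ forces $h_K>0$ on $\sfe$, including at $\pm e_n$. We take $L=\R^n$, $\Xi=\sfe$ and $a=b=e_n$. The first computation gives $\Phi'(0)=-qV(K)$. The second gives $\Phi(t)=nV(K)/(1+t)$, and hence $q=n$, which is a contradiction.

\end{document}
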